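# Survey Propagation Locates the Satisfiability Threshold of Every Rare Boolean Constraint

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Boolean predicate on $k$ inputs defines a random constraint satisfaction problem, obtained by applying it to random lists of literals. The cavity method predicts the satisfiability threshold of each such problem, but the prediction has been proved only for particular predicates, most notably $k$-SAT. We prove it for every predicate of sufficiently large arity that rejects a positive fraction, at most $k^{-100}$, of its inputs. No symmetry, monotonicity or convexity is assumed. We first associate a partial assignment with each cluster of low-energy assignments. We then show that the marginals of these partial assignments are computed by survey propagation, which determines the growth rate of a weighted count of clusters. Finally, we prove that nearly satisfiable formulas become satisfiable when the density is lowered by any fixed amount.

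## 1 Introduction

A basic question about a random constraint satisfaction problem is how many constraints it can carry before its solutions disappear. Mézard, Parisi and Zecchina [16] proposed an answer. Close to the threshold the solutions should form well-separated clusters, and a recursion called *survey propagation* should count them. The threshold should then be the density at which the logarithm of this count, the *complexity*, vanishes.

The prescription makes sense for any predicate. Its proofs for $k$-SAT [3, 10], however, use the special form of a disjunction. For a general predicate, even the standard route to the upper bound is unavailable, because interpolation [11, 23] requires a convexity property that need not hold.

### 1.1 Our contributions

Theorem 1 establishes that the threshold exists and equals the prediction for all predicates whose rejected set is polynomially rare in the arity. The rejected set is otherwise arbitrary.

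For example, the theorem covers the constraint "at least $r$ of the $k$ literals are true" for large $k$ and all $1\le r\le k/3$. The case $r=2$ asks for a $(1,0)$-super solution of random $k$-SAT, meaning a solution that survives every single flip. The case $r=1$ gives another proof of the theorem of Ding, Sly and Sun [10].

The proof works directly with clusters defined by Hamming distance. First moment estimates show that distinct clusters are almost orthogonal or almost antipodal, and that almost all variables are frozen within each cluster. This crude information places the true marginals in a region where survey propagation contracts. Both sides of the threshold come from this contraction.

### 1.2 Organization

- Section 2 defines the model and the recursion, and states the main theorem.
- Section 3 describes clusters and their partial assignments.
- Section 4 shows that survey propagation computes their marginals.
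- Section 5 passes from near-solutions to solutions.
- Section 6 proves the main theorem, and Section 7 concludes.
- The appendices contain the moment calculations.

### 1.3 Previous work

For $k$-SAT, Friedgut [12] proved that the transition is sharp, and increasingly precise bounds were obtained in [1, 8]. Ding, Sly and Sun [10] confirmed the prediction for large $k$. Carenini [6] proved that the limiting threshold exists for all $k\ge3$, and Achlioptas and Vorobyev [3] recently identified it with the prediction for all $k\geq 3$. Zakharov [26] proved existence for not-all-equal SAT.

For general predicates, sharpness around a possibly non-convergent sequence was classified in [9, 13]. Montanari, Restrepo and Tetali [19] located the threshold to leading order under balance and Fourier conditions. Wei and Ermon [25] gave bounds for arbitrary predicates, and Zhang and Gao [27] gave bounds for super solutions. These results do not determine the threshold for the class considered here.

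We use several established ideas.

- Describing a cluster by a partial assignment, and reading surveys as marginals of a law on partial assignments, follows [5, 14].
- The energy-weighted count of clusters comes from [17].
- The estimates of Section 3 adapt those of [1, 2, 15].
- Section 4 combines the pinning lemma [7, 18], the cavity increments of [4], and a contraction argument in the style of [24].
- Section 5 follows the outline of the deletion arguments for $k$-SAT in [3, 21, 22], which build on work of Friedgut and Carenini. Their comparison of short and long clauses uses the form of a disjunction. We replace it by a projection inequality and a self-bounding estimate. The complete-partite argument in that section is in the spirit of [9, 12].

## 2 Background and problem set-up

### 2.1 Random formulas

Fix a nonempty set $V\subset\{\pm1\}^k$ of rejected patterns. A *clause* has $k$ slots, each holding a literal, and it is violated when the values of its literals form a pattern in $V$. The formula $F(n,\alpha)$ has $n$ variables and $\mathrm{Poisson}(\alpha n)$ clauses, with all literals independent and uniform. The *energy* $H(\sigma)$ is the number of clauses violated by $\sigma$.

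Our theorem also holds with $\lfloor\alpha n\rfloor$ clauses, each on distinct variables. Indeed, satisfiability is monotone in the clauses, and the probability that no clause repeats a variable is bounded away from zero.

Put $\varepsilon=|V|/2^k$. We assume throughout that $k$ is large and that $k\le\varepsilon^{-0.01}$. Set
$$
\ell=\ln\frac1\varepsilon,\qquad \gamma=\varepsilon^{1/2},\qquad \theta=\varepsilon^2,\qquad \Lambda=\varepsilon^{-0.1},
$$
$$
I=[\alpha_-,\alpha_+]=\Big[\frac{\ln2}{\varepsilon}-\varepsilon^{-0.4},\ \frac{\ln2}{\varepsilon}+1\Big].
$$
Except in Section 5, densities lie within $o(1)$ of $I$, so that $\alpha\varepsilon=\ln2+O(\varepsilon^{0.6})$. The letter $C$ denotes absolute constants, and $K$ denotes constants depending only on $V$.

We use two standard facts [20].

- *Edge isoperimetry:* the average number $s$ of neighbours outside $V$ of a point of $V$ satisfies $s\ge\log_2(1/\varepsilon)$.
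- *Hypercontractivity:* $\sum_S\rho^{|S|}\hat f(S)^2\le\|f\|_{1+\rho}^2$ for $0\le\rho\le1$.

### 2.2 Survey propagation

A *survey* is a probability vector $\eta=(\eta_+,\eta_-,\eta_*)$. Consider a root variable in $\mathrm{Poisson}(k\alpha)$ clauses. In each clause the root occupies a uniform slot, all signs are independent and uniform, and the other slots hold $k-1$ fresh variables, called *neighbours*.

Give the neighbours independent surveys with law $\nu$, and let each draw a *status* in $\{+,-,*\}$ from its survey. A clause *forbids* the root value $x$ if, with that root value, it is violated however the $*$'s are filled in.

Given the clauses and the surveys, let $p_c^\pm$ be the probability that clause $c$ forbids $\pm$. Let $p_c^*$ be the probability that it forbids at least one value. Define
$$
\Pi^x=\prod_c(1-p_c^x),\qquad Z_\pm=\Pi^\pm-\Pi^*,\qquad Z_*=\Pi^*,\qquad Z=Z_++Z_-+Z_*. \tag{1}
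$$
The root's survey is $(Z_+,Z_-,Z_*)/Z$, and we denote its law by $T_\alpha\nu$. Let $\nu_0$ be the point mass at $(\frac12,\frac12,0)$, and put $\nu_{R+1}=T_\alpha\nu_R$.

For a randomly signed clause with $k$ independent surveys, let $p$ be the probability that it is violated however the $*$'s are filled in. With all surveys drawn from $\lim_R\nu_R$, define
$$
g(\alpha)=\mathbb E\ln(1-p),\qquad \Sigma(\alpha)=\mathbb E\ln Z-(k-1)\alpha\,g(\alpha).
$$
The function $\Sigma$ is the complexity.

**Theorem 1.** *There is an absolute constant $k_0$ such that the following hold whenever $k\ge k_0$ and $0<|V|\le k^{-100}2^k$.*

*(a) For each $\alpha\in I$ the laws $\nu_R$ converge. The complexity is continuous on $I$, is positive at $\alpha_-$, and has a least zero $\alpha_{\rm SP}\in I$.*

*(b) With probability tending to one, $F(n,\alpha)$ is satisfiable if $\alpha<\alpha_{\rm SP}$ and unsatisfiable if $\alpha>\alpha_{\rm SP}$.*

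### 2.3 Contraction of the recursion

Let
$$
\beta(\eta)=\max\Big\{1,\ \frac1{2(1-\eta_+)},\ \frac1{2(1-\eta_-)}\Big\}.
$$
A law on surveys is *regular* if $\mathbb E\beta^2\le1+\varepsilon^{1/3}$ and $\mathbb E\eta_*\le2\varepsilon$.

**Lemma 2.** *If $\nu$ is regular, then so is $T_\alpha\nu$. Moreover, $\mathbb EZ^{-2}\le K$, $\mathbb E(1-p)^{-2}\le K$, and $\mathbb E_\nu\|\eta-(\frac12,\frac12,0)\|^2\le C\varepsilon^{1/3}$.*

In an actual cluster, a variable may be tied to distant variables. We allow for this with a fourth status, written $?$. An *extended survey* is a law on $\{+,-,*,?\}$.

A clause at the root is *sensitive* if it has a neighbour of status $?$ and can be violated by some choice of values for the root and for its $*$ and $?$ neighbours. Only clauses with no $?$ neighbour are said to forbid a value.

Redefine $p_c^\pm$ and $p_c^*$ to include the event that $c$ is sensitive, and retain (1). Let $r$ count the sensitive clauses, and let $b_x$ count the clauses forbidding $x$. Given the clauses and surveys, put
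$$
A=\mathbb P(r\ge1,\ \min b_\pm=0),\qquad A_?=\mathbb P(r\ge1,\ \min b_\pm=0,\ \max b_\pm\le r).
$$
We compare an extended survey $\eta$ with a survey $\eta'$ by
$$
\operatorname{dist}(\eta,\eta')=\|\eta-\eta'\|^2+\Lambda\eta_?\le2+\Lambda,
$$
where the Euclidean norm is taken over the coordinates $+,-,*$.

**Lemma 3.** *Give each neighbour an independent copy of a pair $(\eta,\eta')$, where $\eta'$ has a regular law and $D:=\mathbb E\operatorname{dist}(\eta,\eta')\le\varepsilon^{1/4}$. Primes denote quantities computed from the $\eta'$.*

*Let $W=(W_+,W_-,W_*)\ge0$ and $\varrho\in[0,2]$ be random, with $|W_x-Z_x|\le\varrho$ for each $x$. Write $|W|=\sum_xW_x$ and $Q=|W|\cdot\big\|W/|W|-\eta'_{\rm root}\big\|^2$, with $Q=0$ if $W=0$. Then*
$$
\mathbb E\,\frac{Q+2A+\Lambda A_?}{Z'}+\Lambda\,\mathbb P\big(|W|<Z'/2\big)\le\varepsilon^{0.07}D+K\,\mathbb E\frac{\varrho}{Z'^2}.
$$

Both lemmas are proved in Appendix A. Only the regular surveys appear in denominators, so no tail bound on the actual marginals will be needed.

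Apply Lemma 3 to two regular laws, with $W_x=Z_x$ and $\varrho=0$. The outputs have mean square distance at most
$$
2\,\mathbb E[Q/Z']+2\,\mathbb P(Z<Z'/2)\le D/2.
$$
Thus $\nu_R$ converges in quadratic Wasserstein distance, uniformly in $\alpha$. The limit is regular by Fatou's lemma. Each $\nu_R$ is continuous in $\alpha$, and Lemma 2 makes the logarithms uniformly integrable. It follows that $g$ and $\Sigma$ are continuous, and are the limits of the corresponding expressions for $\nu_R$.

## 3 Clusters as partial assignments

### 3.1 Geometry of low-energy assignments

Let $\mathcal L=\{\sigma:H(\sigma)\le3\theta n\}$. The next two lemmas are proved in Appendix B.

**Lemma 4.** *With probability $1-e^{-\Omega(n)}$, both of the following hold.*

*(a) Any $\sigma,\tau\in\mathcal L$ have distance at most $\gamma n$, or distance at least $(1-\gamma)n$, or satisfy $|\langle\sigma,\tau\rangle|\le\varepsilon^{0.29}n$.*

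*(b) Let $\sigma\in\mathcal L$, and let $J$ be a set of at most $\theta n$ variables occupying at most $\theta n$ slots. There is a set $U\supseteq J$ with $|U|\le\gamma n$ that has the following property. If $\tau$ is within distance $\gamma n$ of $\sigma$ and differs from it outside $U$, then resetting $\tau$ to $\sigma$ outside $U$ strictly lowers its energy.*

**Lemma 5.** *The formula $F(n,\alpha_-+\frac12\varepsilon^{-0.4})$ is satisfiable with probability at least $1/(n+1)$.*

By Lemma 4(a), being within distance $\gamma n$ is an equivalence relation on $\mathcal L$. Its classes are the *clusters*. For a cluster $\mathcal C$, let $H(\mathcal C)$ be its least energy, and let $\sigma_{\mathcal C}$ attain it.

### 3.2 Counting clusters

Fix $y\ge2/\theta$. Define
$$
N(F)=\max_{\mathcal A}\sum_{\sigma\in\mathcal A}e^{-yH(\sigma)},\qquad f_n(\alpha)=\frac1n\,\mathbb E\ln N(F(n,\alpha)),
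$$
where $\mathcal A$ ranges over sets of assignments with pairwise distances at least $n/10$.

Adding a clause changes $\ln N$ by at most $y$. By bounded differences and Poisson tail bounds, $\ln N$ is therefore within any fixed $\delta n$ of its mean with probability $1-e^{-\Omega(n)}$.

The assignments of energy above $\theta n$ have total weight at most $e^{-n}$. Hence, on the event of Lemma 4,
$$
N(F)=\sum_{\mathcal C}e^{-yH(\mathcal C)}+O(e^{-n}). \tag{2}
$$
Let $\mu$ be the law on clusters proportional to $e^{-yH(\mathcal C)}$.

**Lemma 6.** *Fix $t>0$. Along any sequence of $n$ with $f_n(\alpha)\le\varepsilon t/4$, the formula $F(n,\alpha+t)$ is satisfiable with probability $e^{-\Omega(n)}$.*

*Proof.* With probability $1-e^{-\Omega(n)}$, at most $e^{\varepsilon tn/3}$ clusters of $F(n,\alpha)$ contain a solution. By Lemma 4(b) with $J=\emptyset$, the solutions in one cluster agree outside a set of at most $\gamma n$ variables. A new clause therefore eliminates all of them with probability at least $\varepsilon(1-\gamma)^k\ge\varepsilon/2$. So each cluster keeps a solution through $\mathrm{Poisson}(tn)$ new clauses with probability at most $e^{-\varepsilon tn/2}$. A union bound finishes the proof. ∎

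### 3.3 The status of a variable

Call a formula *good* if it satisfies Lemma 4 and every variable occupies at most $\sqrt n$ slots. This fails with probability $o(n^{-10})$.

Let $F$ be good, let $H(\mathcal C)\le2\theta n$, and let $J$ be a bounded set of variables. Write $H_{\mathcal C}(x_J)$ for the least energy in $\mathcal C$ among assignments taking the values $x_J$ on $J$. The *status of $v\notin J$ relative to $J$* is

- $+$ if $H_{\mathcal C}(x_J,x_v=+)<H_{\mathcal C}(x_J,x_v=-)$ for every $x_J$;
- $-$ if the reverse strict inequality holds for every $x_J$;
- $*$ if equality holds for every $x_J$;
- $?$ otherwise.

We also assign $?$ to variables in $J$, and to all variables in clusters of higher energy. We need three properties.

**(P1)** If the status of $v$ relative to $J'\supseteq J$ is not $?$, then it equals the status relative to $J$. To see this, minimize over the values on $J'\setminus J$.

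**(P2)** If $H(\mathcal C)\le2\theta n$, then all but $\gamma n$ variables $v$ have status $\sigma_{\mathcal C}(v)$. This is Lemma 4(b) with $\sigma=\sigma_{\mathcal C}$.

**(P3)** Suppose $F$ is obtained from $F^\circ$ by adding one clause, or one variable with its clauses, and that both formulas are good. Restriction identifies their clusters, apart from clusters of energy above $\theta n$. For the identified clusters, the minima $H_{\mathcal C}$ in $F$ may be computed by extending assignments of the corresponding cluster of $F^\circ$. This holds because adding these clauses, or fixing boundedly many values, changes energies by $O(\sqrt n)$, while $\mathcal L$ has $\theta n$ to spare.

## 4 Survey propagation computes the cluster marginals

### 4.1 Pinning

Call a sequence of pairs $(n,\alpha_n)$ *admissible* if $\alpha_n\to\alpha\in I$ and $\liminf f_n(\alpha_n)>0$. The values of $n$ may run through a subsequence.

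Along such a sequence, $N\ge e^{\Omega(n)}$ with probability $1-e^{-\Omega(n)}$. On that event every atom of $\mu$ is exponentially small, and so is the total mass of clusters of energy above $\theta n$.

Fix an integer $M$. Choose independent lists $J$ and $J_0$ of uniform random variables, with lengths uniform on $\{0,\dots,M^2-1\}$ and $\{0,\dots,M-1\}$ respectively. Unless stated otherwise, statuses are relative to $J$.

Partition the clusters into *cells* according to their statuses on $J_0$. For a cell $a$, let $\eta_{a,v}$ be the law of the status of $v$ under $\mu(\cdot\mid a)$.

Let $\eta_v^R$ be the survey obtained by running $R$ rounds of the recursion on the neighbourhood of $v$, starting from $(\frac12,\frac12,0)$. It is defined arbitrarily if that neighbourhood is not a tree. Put
$$
D_{R,a}=\frac1n\sum_v\operatorname{dist}(\eta_{a,v},\eta_v^R),\qquad D_R=\mathbb E\sum_a\mu(a)D_{R,a},
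$$
where the expectation is restricted to good formulas with $N\ge1$.

Write $o_M(1)$ for a quantity whose upper limit in $n$ tends to zero as $M\to\infty$, with $y$ and $R$ fixed.

**Proposition 7.** *Along every admissible sequence,*
$$
D_R\le(2+\Lambda)2^{-R}+Ke^{-y}+o_M(1).
$$

*Proof.* By symmetry, it suffices to consider a single variable, the root. Let $F^\circ$ be the formula without the root and its clauses, and let $\mu^\circ$ be its cluster law. It is a random formula on $n-1$ variables of density $\alpha_n(1-1/n)^{k-1}$. By (2) and (P3), these formulas again form an admissible sequence. We will show that
$$
D_{R+1}(F)\le\tfrac12D_R(F^\circ)+Ke^{-y}+o_M(1). \tag{3}
$$
Iterating (3) proves the proposition.

Let $\partial$ be the set of neighbours of the root. Up to an event of probability $o(1)$, the root's clauses are as in Section 2.2. Their neighbours are distinct uniform variables, chosen independently of $F^\circ$ and avoiding $J\cup J_0$. Moreover, $\eta^{R+1}_{\rm root}$ is the output of (1) on the neighbours' surveys $\eta^R$ in $F^\circ$.

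*Step 1: each cell meets the hypothesis of Lemma 3.* Discard the cells of $F^\circ$ whose mass is less than the square root of the largest atom of $\mu^\circ$. Their total mass is $o(1)$, and in each remaining cell all conditional atoms are $o(1)$.

By Lemma 4(a), each cluster has at most one nearly antipodal cluster. Two independent samples $\mathcal C,\mathcal C'$ from a remaining cell therefore satisfy
$$
\frac1{n-1}\sum_v\big(\mathbb E\,\sigma_{\mathcal C}(v)\big)^2=\frac1{n-1}\,\mathbb E\langle\sigma_{\mathcal C},\sigma_{\mathcal C'}\rangle\le\varepsilon^{0.29}+o(1).
$$
The law $\nu_R$ has countable support, so local convergence shows that the empirical law of $\eta_v^R$ tends to $\nu_R$ in total variation, in probability. Together with (P2) and Lemma 2, this gives
$$
D_{R,a}\le C\big(\varepsilon^{0.29}+\Lambda\gamma+\varepsilon^{1/3}\big)\le\tfrac12\varepsilon^{1/4}.
$$
Given $F^\circ,J,J_0$ and $a$, the pairs $(\eta_{a,v},\eta_v^R)$ at the neighbours are independent samples from their empirical law, up to a further error $o(1)$. After a change on an event of probability $o(1)$, their second marginal is exactly $\nu_R$. Lemma 3 thus applies to every remaining cell, and $Z'$ is the same for all cells.

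*Step 2: the neighbours are nearly independent.* Let $h_t$ be the expected conditional entropy of the status of a random variable, given the statuses of $t$ other random variables. This sequence decreases and is at most $\ln4$.

The expected relative entropy between the joint law of the statuses on $\partial$ in a cell and the product of its marginals is $\sum_{i<|\partial|}(h_t-h_{t+i})$, where $t$ is the length of $J_0$. Averaging over $t$ bounds this by $|\partial|^2\ln4/M$. By Pinsker's inequality, the expected total variation distance is $o_M(1)$.

Call a cluster *stable* if each $j\in\partial$ whose status is not $?$ has the same status relative to $J\cup J_0\cup(\partial\setminus\{j\})$. Let $w_t$ be the probability that a random variable has status $?$ relative to $t$ random variables. By (P1), $w_t$ is increasing. Averaging its increments over the length of $J$ shows that the unstable clusters have expected mass at most $|\partial|(M+|\partial|)/M^2+o(1)$. This too is $o_M(1)$ after averaging over $|\partial|$.

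*Step 3: adding the root.* For a stable cluster, define $b_\pm$ and $r$ from the statuses on $\partial$. For every root value $x$, and all values $x_{J'}$ on a set $J'$ with $J\subseteq J'\subseteq J\cup J_0$, we claim that
$$
H^\circ_{\mathcal C}(x_{J'})+b_x\ \le\ H_{\mathcal C}(x_{J'},x)\ \le\ H^\circ_{\mathcal C}(x_{J'})+b_x+r. \tag{4}
$$
For the lower bound, reset one at a time the neighbours that disagree with their status $\pm$. Each reset lowers $H^\circ_{\mathcal C}$ by at least one and violates at most one root clause. After these resets, at least $b_x$ root clauses are violated.

For the upper bound, start from a minimizer in $F^\circ$. Its neighbours of status $\pm$ take those values, and its neighbours of status $*$ can be changed at no cost. We can therefore satisfy every root clause that is not sensitive and does not forbid $x$. This proves (4).

Call a cluster *clean* if it is stable, $r=0$ and $\min b_\pm=0$. By (4), a clean cluster keeps its weight and its statuses on $J_0$. Its root has status $+$, $-$ or $*$ according as only $+$, only $-$, or both values are allowed.

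For any other stable cluster, (4) gives two facts. The weight is multiplied by at most $e^{-y}$ unless $\min b_\pm=0$. If $\min b_\pm=0$, the root can have status $?$ only when $r\ge1$ and $\max b_\pm\le r$.

Let $W_{a,x}$ be the $\mu^\circ(\cdot\mid a)$-mass of the clean clusters with root status $x$. Steps 1 and 2 give errors $\varrho_a\in[0,2]$, each at most $e^{-y}$ plus a term of $\mu^\circ$-averaged mean $o_M(1)$, such that:

- $|W_{a,x}-Z_{a,x}|\le\varrho_a$;
- the other clusters in $a$ have reweighted conditional mass at most $A_a+\varrho_a$;
- the clusters in $a$ with root status $?$ have reweighted conditional mass at most $A_{?,a}+\varrho_a$.

*Step 4: contraction.* Let $Y$ be the total reweighted mass, so that $Y\ge\sum_a\mu^\circ(a)|W_a|$. Split each cell of $F$ into its clean part and the rest. Each clean part comes from a single cell of $F^\circ$. By convexity of the squared norm,
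$$
D_{R+1}(F)\le\mathbb E\min\Big\{2+\Lambda,\ \frac1Y\sum_a\mu^\circ(a)\big(Q_a+2A_a+\Lambda A_{?,a}+K\varrho_a\big)\Big\}+o(1).
$$
If $Y\ge Z'/4$, we replace $1/Y$ by $4/Z'$. If $Y<Z'/4$, the cells with $|W_a|<Z'/2$ have mass at least $1/2$. That event therefore has probability at most $2\,\mathbb E\sum_a\mu^\circ(a)\mathbf 1\{|W_a|<Z'/2\}$.

Lemma 3 now gives
$$
D_{R+1}(F)\le C\varepsilon^{0.07}D_R(F^\circ)+K\,\mathbb E\sum_a\mu^\circ(a)\frac{\varrho_a}{Z'^2}+o(1).
$$
The variable $Z'^{-2}$ is integrable, with a fixed law. Hence the second term is at most $Ke^{-y}+o_M(1)$, which proves (3). ∎

### 4.2 Increments of the cluster count

**Proposition 8.** *For every $\delta>0$, all sufficiently large $y$ have the following property. For every $\kappa>0$, all large $n$, and every $\alpha\in I$ with $f_n(\alpha)\ge\kappa$,*
$$
|f_n'(\alpha)-g(\alpha)|\le\delta,\qquad |nf_n(\alpha)-(n-1)f_{n-1}(\alpha)-\Sigma(\alpha)|\le\delta.
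$$

*Proof.* By compactness, it suffices to work along admissible sequences. We keep the notation of the preceding proof.

By (2) and (P3), $N(F)/N(F^\circ)=Y+o(1)$. Also $e^{-yd}\le Y\le1$ up to exponentially small errors, where $d$ is the degree of the root. Formulas that are not good, or for which $N$ is not exponentially large, contribute $o(1)$ to expected logarithms. Indeed, these events have probability $o(n^{-10})$, and $|\ln N|$ is at most $n$ plus $y$ times the number of clauses.

The quantities $Z$ and $A$ are probabilities under product laws, and $A'=0$. Coupling the statuses one neighbour at a time therefore gives $\mathbb E|Y-Z'|\le K\zeta$, where $\zeta=\sqrt{D_R}+e^{-y}+o_M(1)$. Since $\mathbb EZ'^{-2}\le K$,
$$
\mathbb P\big(|Y/Z'-1|>\zeta^{1/4}\big)\le\mathbb P\big(|Y-Z'|>\zeta^{1/2}\big)+\mathbb P\big(Z'<\zeta^{1/4}\big)\le K\zeta^{1/2}.
$$
Cauchy–Schwarz then gives $\mathbb E|\ln Y-\ln Z'|\le Ky\zeta^{1/4}$. Let $n$, $M$ and $R$ tend to infinity in this order. By Proposition 7, the expected increment from adding the root is $\mathbb E\ln Z$, with asymptotic error at most $Kye^{-y/8}$.

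Next add a single clause, and let $\partial$ be its $k$ variables. Consider a stable cluster with no $?$ on $\partial$. The proof of (4) shows that its energy rises by one if the clause is violated for every filling of the $*$'s, and is unchanged otherwise. The same estimate, with $1-p'$ in place of $Z'$, shows that the expected increment is $g(\alpha)$ with error at most $Kye^{-y/8}$. By Poisson differentiation, this increment is $f_n'(\alpha)$.

Finally, $F(n-1,\alpha)$ has on average $(k-1)\alpha+o(1)$ more clauses than $F^\circ$. Subtracting their contribution from that of the root gives $\Sigma(\alpha)$. Choosing $y$ large completes the proof. ∎

## 5 From near-solutions to solutions

This section needs only $k\ge3$ and $\varepsilon<1/4$. Here $K$ may also depend on $\alpha$.

**Proposition 9.** *Suppose that $\min_\sigma H(\sigma)/n\to0$ in probability for $F(n,\alpha)$. Then $F(n,\alpha')$ is satisfiable with probability tending to one for every $\alpha'<\alpha$.*

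Let clauses arrive at rate one during $[0,\alpha n]$. We also need perturbations of this process.

A *system of size $q$* has at most $q$ marked variables, some of which are *removed*. It has a nonnegative integer initial energy that depends only on the marked variables, and it receives those arriving clauses that avoid the removed variables. Let $m_t$ be its least energy at time $t$, and let $S_t$ be the set of minimizers. Put
$$
T_j=\min\{\alpha n,\ \inf\{t:m_t>j\}\}.
$$

A *test* is given by a proper subset $B$ of $\{\pm1\}^{k'}$, where $2\le k'\le k$. It is applied to $k'$ independent uniform literals on variables that are not removed, and it costs one unit if their values lie in $B$. Let $\pi_B(S)$ be the probability that every $\sigma\in S$ pays this cost. Adding the test at time zero decreases $T_j$ on average by
$$
X_B=\mathbb E\int_0^{\alpha n}\mathbf 1\{m_t=j\}\,\pi_B(S_t)\,dt.
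$$
Write $\pi_0$ and $X_0$ for the test that charges unless all of its $k$ literals are true. By sign symmetry, $\pi_B\le\pi_0$ for every test.

**Lemma 10.** *Put $\chi=k^k$, and let $0<u\le1$.*

*(a) If $B$ has density less than $1/2$, then $\pi_B\le\pi_0^{k/(k-1)}$.*

*(b) Suppose $q\le n/(2k)$. From the first time at which $m_t=j$ and $\pi_0(S_t)\ge u$, the remaining time at level $j$ has second moment at most $Ku^{-2\chi}$.*

*(c) $X_0\le K(1+q)$ for every system and every level $j$.*

*Proof.* (a) Consider the set of literal lists on which all of $S$ pays. Deleting any one coordinate from $B$ leaves a proper subset of the smaller cube. Each $(k'-1)$-dimensional projection of our set of lists therefore has measure at most $\pi_0$. The Loomis–Whitney inequality gives $\pi_B^{k'-1}\le\pi_0^{k'}$, which implies the claim.

(b) Take $k$ rows of $k$ independent literals. By repeated use of Jensen's inequality, with probability at least $u^\chi$ none of the $k^k$ transversals is entirely true under any $\sigma\in S_t$. On this event, each $\sigma\in S_t$ makes some row entirely false.

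Fix $z\in V$, and change signs so that an entirely false row has pattern $z$. The rows become $k$ independent uniform clauses. Each block of $k$ arrivals thus eliminates $S_t$, and so raises the energy, with probability at least $u^\chi$. The arrival rate is at least $1/2$, and the claim follows.

(c) Let $\Xi$ be the supremum of $X_0/(1+q)$ over all systems and levels. It is finite, since $X_0\le\alpha n$. If $B$ has density less than $1/2$, then (a) and (b) give
$$
X_B\le\big(u^{1/(k-1)}\Xi+K\big)(1+q)+Ku^{-\chi}. \tag{5}
$$
For $q>n/(2k)$ this holds trivially, because $X_B\le\alpha n$.

To bound $X_0$ we may likewise assume $q\le n/(2k)$. Let $J$ be the set of variables of the test. Except with probability $K(1+q)/n$, these variables are distinct and unmarked, and no arriving clause has two slots in $J$. The exceptional event contributes at most $K(1+q)$.

Otherwise, remove $J$ to obtain a system $\mathcal B$. Removal can only increase $T_j$. Give the variables of $J$ the values that make the test's literals true. Each of the $d$ received clauses through $J$ then becomes a test of arity $k-1$ and density at most $2\varepsilon$. These tests are independent of the arrivals in $\mathcal B$, and $d$ is Poisson with mean at most $K$.

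At every time, the least energy of the original system with its test is at most that of $\mathcal B$ with all $d$ tests. So the decrease in $T_j$ is at most the decrease caused by adding these $d$ tests to $\mathcal B$.

Add them one at a time, marking their variables and absorbing each into the initial energy. Every intermediate system has size at most $q+k+kd$. By (5),
$$
\Xi\le Ku^{1/(k-1)}\,\Xi+Ku^{-\chi}.
$$
A sufficiently small constant $u$ now gives $\Xi\le K$. ∎

*Proof of Proposition 9.* Use the unperturbed system, and fix $j\ge1$ and $\lambda\ge1$.

Suppose that $T_{j-1}<t<T_j-\lambda$. A minimizer at time $t+\lambda$ violates $j$ clauses, all of which arrived by time $t$. Deleting any one of them makes the least energy equal to $j-1$ at both times. The Mecke formula for Poisson processes therefore gives
$$
j\,\mathbb E(T_j-T_{j-1}-\lambda)_+\le\alpha n\,\mathbb E\int_0^{\alpha n-\lambda}\mathbf 1\{m_t=m_{t+\lambda}=j-1\}\,\pi_V(S_t)\,dt.
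$$
By Lemma 10(a) and (c), the times with $\pi_0(S_t)<u$ contribute at most $Ku^{1/(k-1)}$ to the expected integral. By Lemma 10(b) and the inequality $(x-\lambda)_+\le x^2/\lambda$, the other times contribute at most $Ku^{-2\chi}/\lambda$.

Take $u=\lambda^{-1/(4\chi)}$ and put $b=1/(4k\chi)$. Then
$$
\mathbb E(T_j-T_{j-1})\le\lambda+Kn\lambda^{-b}/j.
$$
Choosing $\lambda=(n/j)^{1/(1+b)}$ and summing over $j\le\delta n$ gives
$$
\mathbb E\big(T_{\lfloor\delta n\rfloor}-T_0\big)\le K\delta^{b/(1+b)}n.
$$
By hypothesis, $T_{\lfloor\delta n\rfloor}=\alpha n$ with probability tending to one. Markov's inequality yields
$$
\limsup_n\mathbb P(T_0\le\alpha'n)\le\frac{K\delta^{b/(1+b)}}{\alpha-\alpha'}.
$$
Now let $\delta\to0$. ∎

## 6 Locating the threshold

We now prove Theorem 1. Convergence and continuity were established in Section 2.3.

Lemmas 5 and 6 show that, for every fixed $y$, we have $f_n(\alpha_-)>\varepsilon^{0.6}/8$ for all large $n$. Summing the second estimate of Proposition 8 over $n$ gives
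$$
\limsup_n|f_n(\alpha_-)-\Sigma(\alpha_-)|\le\delta
$$
for large $y$. In particular, $\Sigma(\alpha_-)>0$. Define
$$
G(\alpha)=\Sigma(\alpha_-)+\int_{\alpha_-}^\alpha g(t)\,dt.
$$
This function is strictly decreasing, because $\mathbb Ep\ge(1-2k\varepsilon)\varepsilon>0$.

Fix $\alpha$ with $G(\alpha)>0$, and take $\delta$ so small that $(2+|I|)\delta<G(\alpha)/2$. Integrate the first estimate of Proposition 8 from $\alpha_-$, with $\kappa=G(\alpha)/4$. For as long as $f_n\ge\kappa$, we obtain $|f_n-G|\le(2+|I|)\delta$. By continuity, $f_n$ never falls to $\kappa$ on $[\alpha_-,\alpha]$. Hence
$$
\lim_{y\to\infty}\limsup_{n\to\infty}|f_n(\alpha)-G(\alpha)|=0\qquad\text{whenever }G(\alpha)>0. \tag{6}
$$
Summing the second estimate over $n$, now at density $\alpha$, shows that $\Sigma(\alpha)=G(\alpha)$.

Jensen's inequality gives $f_n(\alpha_+)\le\ln2-\alpha_+\varepsilon(1-e^{-y})$, which is negative for large $y$. By (6), $G(\alpha_+)\le0$. So $G$ has a zero in $I$, and by continuity this is the least zero $\alpha_{\rm SP}$ of $\Sigma$. This proves part (a).

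Let $\alpha_-\le\alpha<\alpha_{\rm SP}$. For every large $y$, (6) and concentration imply that, with probability tending to one,
$$
1\le N\le2^ne^{-y\min H}.
$$
Since $y$ is arbitrary, $\min H/n\to0$ in probability. Proposition 9 then gives satisfiability at every density below $\alpha_{\rm SP}$.

Finally, fix $t>0$ and choose $\alpha<\alpha_{\rm SP}$ with $G(\alpha)<\varepsilon t/8$. By (6), $f_n(\alpha)\le\varepsilon t/4$ for large $y$ and $n$. Lemma 6 and monotonicity give unsatisfiability at $\alpha_{\rm SP}+t$. This proves part (b). ∎

## 7 Conclusion

For rare Boolean constraints, the survey propagation prediction is exact regardless of the shape of the rejected set. The moment estimates use that set only through its density and the isoperimetric and hypercontractive inequalities.

We have not optimized the exponent $100$ or estimated $k_0$. The theorem makes no claim for small arity, or for predicates that reject a constant fraction of their inputs. Determining the full class of predicates for which the prediction holds remains open.

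## Appendix A. Proofs for the recursion

### A.1 Estimates for one clause

For an extended survey, put $\xi=|\eta_+-\eta_-|+\eta_*+\eta_?$. Each value is compatible with the status with probability at most $(1+\xi)/2$.

Fix a neighbour $j$ in a clause. Leave the root and $j$ unrestricted, and sum over the patterns of $V$. This gives
$$
p^x\le4\varepsilon\prod_{l\ne j}(1+\xi_l). \tag{7}
$$
The same bound holds conditionally on the status of $j$.

For an ordinary survey, the $*$ can be filled in at random so that each value has probability at least $1/(2\beta)$. At least half of the patterns on the neighbours other than $j$ satisfy the clause whatever the values of the root and of $j$. Hence, for ordinary surveys,
$$
1-p^x\ge\tfrac12\prod_{l\ne j}\beta_l^{-1}. \tag{8}
$$

If all neighbours have status $\pm$, the random signs make the pattern uniform. The clause then forbids a specified root value, and not the other one, with probability $\varepsilon s/k$. By edge isoperimetry,
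$$
k\alpha\,\mathbb E(p^*-p^\pm)\ge(1-C\varepsilon^{0.6})\big(1-k\,\mathbb E[\eta_*+\eta_?]\big)\,\ell. \tag{9}
$$

We will repeatedly use the Poisson identity $\mathbb E\prod_c\phi_c=\exp\big(k\alpha\,\mathbb E[\phi-1]\big)$.

### A.2 Proof of Lemma 2

For ordinary surveys, $\xi\le\beta-1+2\eta_*$. Regularity therefore gives $\mathbb E\xi\le2\varepsilon^{1/3}$, which proves the last assertion. It also gives
$$
\big(\mathbb E[\beta^2(1+\xi)^2]\big)^k\le2.
$$

Let $\phi=(1-p^+)/(1-p^-)$. Changing the root's sign exchanges $\phi$ and $1/\phi$. By (7) and (8),
$$
\mathbb E(\phi^2-1)=\tfrac12\mathbb E(\phi-\phi^{-1})^2\le C\varepsilon^2.
$$
Thus $U=\Pi^+/\Pi^-$ satisfies $\mathbb E(U-U^{-1})^2\le Ck\varepsilon$. At the root, $\beta\le\max(U,U^{-1})$. It follows that
$$
\mathbb E\beta^2\le1+C\sqrt{k\varepsilon}\le1+\varepsilon^{1/3}.
$$

Since $Z\ge\Pi^+$, the root also satisfies
$$
\eta_*\le\Pi^*/\Pi^+\le\prod_c\big(1-(p_c^*-p_c^+)\big).
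$$
By (9), the right side has mean at most $2\varepsilon$. Hence $T_\alpha\nu$ is regular.

Finally, $Z\ge\Pi^+$ and (8) give $\mathbb EZ^{-2}\le e^{Ck\alpha}$. The argument for (8) also gives $1-p\ge\frac12\prod_{l=1}^k\beta_l^{-1}$, which bounds $\mathbb E(1-p)^{-2}$. ∎

### A.3 Proof of Lemma 3

We have $\eta_?\le2\|\eta-\eta'\|$, so $\mathbb E\xi\le C\varepsilon^{1/8}$. Put $\Gamma=\beta(\eta')(1+\xi)(1+\xi')$. Then $\mathbb E\Gamma^2\le1+C\varepsilon^{1/8}$, and hence $(\mathbb E\Gamma^2)^k\le2$.

For one clause let $\phi^x=(1-p^x)/(1-p'^x)$. Replacing the surveys one at a time, and using (7) and (8), gives
$$
|\phi^x-1|\le C\varepsilon\sum_j\|\eta_j-\eta_j'\|\prod_{l\ne j}\Gamma_l.
$$
Consequently,
$$
k\alpha\,\mathbb E(\phi^x-1)^2\le Ck^3\varepsilon D,\qquad k\alpha\,\mathbb E|\phi^x-1|\le Ck^2\sqrt D\le C\varepsilon^{0.1}. \tag{10}
$$

**Products over the clauses.** Let $X^x=\Pi^x/\Pi'^x=\prod_c\phi^x_c$. The Poisson identity and (10) give
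$$
|\mathbb EX^x-1|\le C\varepsilon^{0.1},\qquad \operatorname{Var}X^x\le Ck^3\varepsilon D,\qquad \mathbb E(X^x-1)^2\le Ck^4D. \tag{11}
$$
Sign symmetry gives $\mathbb E(\phi^+)^2-\mathbb E\phi^+\phi^-=\frac12\mathbb E(\phi^+-\phi^-)^2$. Another application of the Poisson identity therefore yields
$$
\mathbb E(X^+-X^-)^2\le Ck^3\varepsilon D. \tag{12}
$$

Next,
$$
\eta'_{{\rm root},*}\le\prod_c\psi_c,\qquad \psi=\frac{1-p'^*}{1-p'^+}\in[0,1],
$$
and $\mathbb E\prod_c\psi_c\le2\varepsilon$ by (9). Tilting by $\prod_c\psi_c$ thins the Poisson process of clauses. Thinning preserves the bounds (10), and hence (11). Therefore
$$
\mathbb E\big[(\eta'_{{\rm root},*})^2(X^*-X^+)^2\big]\le Ck^4\varepsilon D. \tag{13}
$$

**The terms involving $W$.** If $|X^x-1|\le1/10$ for all $x$, then $Z\ge0.7Z'$. If also $\varrho\le Z'/15$, then $|W|\ge Z'/2$. By (11) and the inequalities of Chebyshev and Markov,
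$$
\mathbb P(|W|<Z'/2)\le Ck^3\varepsilon D+C\,\mathbb E[\varrho^2/Z'^2]. \tag{14}
$$
On the event in (14), $Q/Z'\le1$.

The linear map $\Pi\mapsto(Z_x-Z\eta'_{{\rm root},x})_x$ has bounded coefficients and vanishes at $\Pi'$. Applying it to $\Pi-X^+\Pi'$ gives
$$
\frac{\big\|W-|W|\eta'_{\rm root}\big\|}{Z'}\le C\Big(|X^--X^+|+\eta'_{{\rm root},*}|X^*-X^+|+\frac{\varrho}{Z'}\Big).
$$
When $|W|\ge Z'/2$, the ratio $Q/Z'$ is at most twice the square of the left side. By (12)–(14),
$$
\mathbb E[Q/Z']\le Ck^4\varepsilon D+C\,\mathbb E[\varrho^2/Z'^2]. \tag{15}
$$

**The terms involving $?$.** Let $\omega=\mathbb E\eta_?\le D/\Lambda$, and let $e_c$ be the probability that clause $c$ is sensitive. By (7) and (8),
$$
k\alpha\,\mathbb E\frac{e_c}{1-p_c'^x}\le Ck^2\omega.
$$
For $A$, bound the indicator of the defining event by $\sum_{x=\pm}r\,\mathbf 1\{b_x=0\}$. For $A_?$, bound it by $\sum_{x=\pm}r\,2^{r-b_{-x}}\mathbf 1\{b_x=0\}$. Averaging over the statuses gives
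$$
A\le\sum_{x=\pm}\sum_ce_c\prod_{c'\ne c}\big(1-p^x_{c'}+e_{c'}\big),
$$
$$
A_?\le\sum_{x=\pm}\sum_c2e_c\prod_{c'\ne c}\Big(1-p^x_{c'}+2e_{c'}-\tfrac12(p^*_{c'}-p^x_{c'})\Big).
$$
Divide the term indexed by $x$ by $\Pi'^x\le Z'$. The Mecke formula, the Poisson identity and (10) give $\mathbb E[A/Z']\le Ck^2\omega$.

For $A_?$ there is an additional factor of at most $\exp\big(-\frac12k\alpha\,\mathbb E[p^*-p^x]\big)$, which is at most $2\sqrt\varepsilon$ by (9). Hence $\mathbb E[A_?/Z']\le Ck^2\sqrt\varepsilon\,\omega$.

Combining these bounds with (14) and (15), the coefficient of $D$ is at most
$$
C\big(\Lambda k^4\varepsilon+k^2/\Lambda+k^2\sqrt\varepsilon\big)\le\varepsilon^{0.07}.
$$
The error terms have the stated form because $\varrho^2\le2\varrho$. ∎

## Appendix B. Proofs for random formulas

Let $h$ be the binary entropy in nats. We will use
$$
h(x)-(1-\varepsilon^x)\ln2\le-10^{-3}\min(x\ell,1)\qquad(\varepsilon^{0.65}\le x\le0.475). \tag{16}
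$$
There are three ranges to check.

- If $x\ell\le0.05$, then $h(x)\le x(0.65\ell+1)$, while $(1-\varepsilon^x)\ln2\ge0.675x\ell$.
- If $0.05/\ell\le x\le\ell^{-1/2}$, then $h(x)$ is small, while $(1-\varepsilon^x)\ln2\ge0.03$.
- If $x\ge\ell^{-1/2}$, then $\varepsilon^x$ is small, while $\ln2-h(x)\ge0.00125$.

For two assignments, write $\rho=\langle\sigma,\tau\rangle/n$ and $x=(1-|\rho|)/2$. Recall that $h(x)\le\ln2-\rho^2/2$.

### B.1 Proof of Lemma 4

**(a)** By hypercontractivity, a random clause is violated by both $\sigma$ and $\tau$ with probability
$$
P_2\le\varepsilon^{2/(1+|\rho|)}\le\varepsilon^{1+x}.
$$
Give weight $\varepsilon$ to each clause violated by at least one of them. Markov's inequality then gives
$$
\mathbb P(\sigma,\tau\in\mathcal L)\le\varepsilon^{-6\theta n}\exp\big(-\alpha n(1-\varepsilon)(2\varepsilon-P_2)\big).
$$
The expected number of such pairs with a given $\rho$ is therefore at most
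$$
\exp\Big(n\big[h(x)-(1-P_2/\varepsilon)\ln2+C\varepsilon^{0.6}\big]\Big).
$$
For $\gamma\le x\le0.475$, the bracket is negative by (16). For $\varepsilon^{0.29}\le|\rho|\le0.05$, it is at most $-\frac12\varepsilon^{0.58}+\varepsilon^{0.9}+C\varepsilon^{0.6}<0$. Summing over $\rho$ proves (a).

**(b)** Fix $\sigma\in\mathcal L$. A slot is *critical* if its clause is satisfied by $\sigma$ but becomes violated when the value in that slot alone is changed. For disjoint sets of variables $U$ and $E$, define:

- $\operatorname{loss}(E\mid U)$, the number of clauses with no slot in $U$ and exactly one slot in $E$, that slot being critical;
- $\operatorname{gain}(E\mid U)$, the number of clauses that meet $E$ and can be violated by changing some, possibly none, of their slots in $U$.

Start with $U=J$. While there is a nonempty set $E$ outside $U$ with $|E|\le\gamma n$ and $\operatorname{loss}(E\mid U)\le\operatorname{gain}(E\mid U)$, add $E$ to $U$.

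If the process stops with $|U|\le\gamma n$, then $U$ has the required property. Indeed, resetting a set $E$ of flipped variables lowers the energy by at least $\operatorname{loss}(E\mid U)-\operatorname{gain}(E\mid U)>0$.

Otherwise, stop at the first time when $|U|=un$ with $\gamma<u\le2\gamma$. Let $P$ count the clauses that have exactly one slot in $U$, that slot being critical. Consider also the satisfied clauses that have at least two slots in $U$ and can be violated by changing those slots. Let $P'$ be the total number of their slots in $U$.

The losses sum to at least $P-\theta n$, and the gains sum to at most $3k\theta n+P'$. Thus
$$
P-P'\le4k\theta n\qquad\text{and}\qquad H(\sigma)\le3\theta n. \tag{17}
$$
For fixed $\sigma$ and $U$, the probability of (17) is at most $e^{C\varepsilon n}\,\mathbb E\big[\varepsilon^{H(\sigma)}4^{P'-P}\big]$. By the Poisson identity, the logarithm of this expectation is at most
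$$
\alpha n\Big[-(1-\varepsilon)\varepsilon-\tfrac34\varepsilon s\,u(1-u)^{k-1}+\varepsilon\sum_{j\ge2}\binom kj(8u)^j\Big].
$$
Sum over the $2^n\binom n{un}$ choices of $\sigma$ and $U$, and use $s\ln2\ge\ell$. The resulting exponent, divided by $n$, is at most
$$
C\varepsilon^{0.6}+u\big(\ln(e/u)-0.74\,\ell+Ck^2u\big)\le C\varepsilon^{0.6}-0.2\,\gamma\ell<0.
$$
A union bound over $u$ completes the proof. ∎

### B.2 Proof of Lemma 5

We seek a weight $w(z)=\mathbf 1\{z\notin V\}\,a(z)$, with $a$ affine, such that $\mathbb Ew=1$ and $\mathbb E[wz_i]=0$ for all $i$.

The matrix of this linear system differs from the identity by at most $(k+1)\varepsilon$ in the $\ell^1$ operator norm. So a solution exists with $|a-1|\le Ck\varepsilon$, and in particular $w\ge0$.

For $|S|\ge2$, the coefficient $\hat w(S)$ is the negative of the corresponding coefficient of $a\mathbf 1_V$. By hypercontractivity,
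$$
\Phi(\rho):=\sum_{|S|\ge2}\hat w(S)^2|\rho|^{|S|}\le(1+Ck\varepsilon)\,\varepsilon^{2/(1+|\rho|)}.
$$

Let $X=\sum_\sigma\prod_cw(z_c(\sigma))$, where $z_c(\sigma)$ is the pattern of clause $c$ under $\sigma$. Then $X>0$ implies satisfiability, and
$$
\frac{\mathbb EX^2}{(\mathbb EX)^2}\le\sum_\rho\exp\big(n[h(x)-\ln2+\alpha\Phi(\rho)]\big).
$$
At the stated density, $\alpha\varepsilon(1+Ck\varepsilon)\le\ln2-\varepsilon^{0.6}/3$. Each bracket is therefore nonpositive.

- For $x\le\varepsilon^{0.65}$, use $h(x)\le\varepsilon^{0.64}$.
- For $\varepsilon^{0.65}\le x\le0.475$, use (16).
- For $|\rho|\le0.05$, use $\alpha\Phi(\rho)\le400\rho^2\alpha\Phi(0.05)\le\rho^2/2$.

The ratio is thus at most $n+1$, and Cauchy–Schwarz gives the result. ∎
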